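\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\pr}{\mathfrak{p}}
\newcommand{\ek}{\mathsf{e}_k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Gaussian Approximation and the Excitation Spectrum of Strongly Repelling Quantum Particles on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
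We study $n$ quantum particles on a circle of length $L=n\ell$ with a convex, strongly repelling pair potential, for example $V(x)=gx^{-s}$ with any $s>2$ and $g>0$. We prove that at every fixed density they form a harmonic fluid (Luttinger liquid) as $n\to\infty$, as predicted by Haldane. The ground state energy per particle $\en(\ell)$ is $C^2$ with $\en''>0$. In the ground state, the long-wave displacements are asymptotically Gaussian and log-correlated, exactly as in the Circular $\beta$-ensemble with $\beta=\frac{2}{\pi}\ell^2\sqrt{\en''(\ell)}$. The rescaled low-lying eigenvalues converge, with multiplicities, to those of a free boson field. The proof uses neither a small parameter nor exact solvability.
\end{abstract}

\section{Introduction}
The Circular $\beta$-ensemble is the law of $n$ points $e^{i\theta_j}$ on the unit circle with density proportional to
\begin{equation}\label{cbe}
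\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{\beta}.
\end{equation}
For $\beta=1,2,4$ it was introduced by F.~Dyson as a model of random unitary matrices. In 1988, K.~Johansson \cite{J} proved the Central Limit Theorem for its linear statistics.

\begin{theorem}\label{joh}
Let $f\in C^{1+\gamma}(S^1)$, $\gamma>0$, be a real function with Fourier coefficients $c_p$. Then $\sum_j f(\theta_j)-nc_0$ converges in law to $N\big(0,\frac2\beta\sum_{p\in\Z}|p||c_p|^2\big)$.
\end{theorem}

There is a simple heuristic for this result. Put $\theta_j=\frac{2\pi j}{n}+\frac{t_j}{n}+const$ with $\sum_j t_j=0$, and expand the logarithm of (\ref{cbe}) to second order. One obtains a Gaussian density proportional to
\begin{equation}\label{gauss}
\exp\Big\{-\frac{\beta}{16}\sum_{j\ne k}\frac{(t_j-t_k)^2}{n^2\sin^2(\pi(j-k)/n)}\Big\},
\end{equation}
which describes a log-correlated field and gives the same limit as Theorem \ref{joh}. A.~Soshnikov and Y.~Xu \cite{SX} asked in what sense the cubic and higher terms may be dropped. They replaced the logarithmic energy by $\sum_{j\ne k}\sin^{-2}\frac{\theta_j-\theta_k}{2}$ and proved that the resulting Gibbs measure is Gaussian in total variation. However, the microscopic temperature of their model is of order $n^{-2}$, and its limit is a continuous process rather than a log-correlated field. See \cite{Bou} for classical Riesz gases at fixed temperature.

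The two interactions are related in another way. In 1971, B.~Sutherland \cite{Su} found that (\ref{cbe}) is the square of the ground state of
\begin{equation}\label{suth}
-\frac12\sum_j\partial_{\theta_j}^2+\frac{\beta(\beta-2)}{16}\sum_{j<k}\sin^{-2}\frac{\theta_j-\theta_k}{2}.
\end{equation}
Thus the Circular $\beta$-ensemble is itself a strongly repelling gas, whose randomness is zero-point motion. Seen this way, the question of \cite{SX} is one instance of a basic prediction of many-body theory, made by F.~D.~M.~Haldane \cite{H} in 1981. It says that in a one-dimensional quantum fluid the anharmonic terms do nothing at long wavelengths except change one constant. More precisely, the density fluctuations are Gaussian and log-correlated, the low-lying excitation energies on a circle of length $L$ are
\begin{equation}\label{hal}
\frac{2\pi c_s}{L}\Big(KJ^2+\sum_{p\ne0}|p|N_p\Big),\qquad J\in\Z,\quad N_p\in\{0,1,2,\dots\},
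\end{equation}
and both the sound velocity $c_s$ and the Luttinger parameter $K$ are determined by the compressibility. We refer to \cite{Caz} for a survey, and to \cite{Cit} for numerical evidence in the dipolar gas $V(x)=gx^{-3}$.

The rigorous results known to us are of three kinds. Some models are exactly solvable \cite{Lieb,ML,Su}; for (\ref{cbe}), very fine statements are now available \cite{As,CMNN}. Weakly interacting fermions have been treated by the renormalization group \cite{BGPS,BFM}. The excitation spectrum of the Bose gas is known in mean-field and dilute scaling limits \cite{Sei,BBCS}. To our knowledge, neither the Gaussian limit nor (\ref{hal}) has been proved for a non-solvable continuum gas at fixed density and arbitrary coupling.

The purpose of this paper is to prove both, together with the formulas for $c_s$ and $K$, for a class of convex potentials that includes $gx^{-s}$ for all $s>2$ and $g>0$. In particular, Theorem \ref{joh} holds in the ground state of each of these gases, with $\beta=2/K$.

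Our starting point is the observation of H.~Brascamp and E.~Lieb \cite{BL75,BL} that ordered particles with a convex repulsion have a log-concave ground state. That convexity leads to a Gaussian limit through homogenization is due to A.~Naddaf and T.~Spencer \cite{NS} for lattice interface models; see also \cite{GOS,AT}, and \cite{AW} for the $C^2$ regularity of the surface tension. Here the spring constants are unbounded above and below, the interaction has infinite range, and we also need all low-lying eigenfunctions. We therefore use the description of the ground state by stochastic control \cite{GM}, and drive all systems by the same noise, as in \cite{FS}. Homogenization then gives sharp upper bounds on both the position and the momentum fluctuations of each long wave. Their product saturates the uncertainty principle, which forces the wave to be Gaussian. The sum rules involved go back to R.~Feynman \cite{Fey}.

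Throughout the paper, $c$ and $C$ denote positive constants that may change from line to line. They do not depend on $n$ and are locally uniform in $\ell\in(0,\infty)$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The inner product on $\C^n$ is conjugate linear in its first argument.

\section{Set up and notations}
We assume that $V\in C^3(0,\infty)$ tends to zero at infinity and that, for some $s>2$, $0<\delta<1$ and $q>0$,
\begin{equation}\label{V}
\begin{gathered}
V(x)\ge cx^{-s}\quad(x\le1),\qquad V''(x)\ge c(1+x)^{-q},\\
V''(x)+x|V'''(x)|\le Cx^{-3-\delta}(1+x^{-q}).
\end{gathered}
\end{equation}
In particular, $V$ is positive and decreasing. Consider $n\ge3$ particles on a circle of length $L=n\ell$. Label them so that $x_0<\dots<x_{n-1}<x_0+L$, and put $x_{j+n}=x_j+L$. Define
$$z_{j,r}=x_{j+r}-x_j,\qquad y_j=z_{j,1},\qquad m_{j,r}=V''(z_{j,r}).$$
Each particle interacts with all periodic images, so the Hamiltonian is
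\begin{equation}\label{ham}
\mathbf H=-\frac12\sum_{j=0}^{n-1}\partial_{x_j}^2+U,\qquad U=\sum_{j=0}^{n-1}\sum_{r\ge1}V(z_{j,r}).
\end{equation}
We take the Friedrichs extension from smooth symmetric functions supported away from collisions. This describes bosons, or equivalently fermions when $n$ is odd.

Write $x_j=j\ell+\psi+u_j$, where $u$ lies in the hyperplane $\Gamma=\{\sum_j u_j=0\}$. Then $u$ ranges over the open simplex $D=\{u\in\Gamma: y_j>0 \text{ for all } j\}$. Let $H=-\frac12\Delta+U$ on $D$, with Dirichlet conditions, and let $(Su)_j=u_{j+1}$. A basis of eigenfunctions of $\mathbf H$ is given by $e^{2\pi i\mathsf P\psi/L}\Phi(u)$, where $\mathsf P\in\Z$,
\begin{equation}\label{sep}
H\Phi=E\Phi,\qquad \Phi\circ S=e^{-2\pi i\mathsf P/n}\Phi,
\end{equation}
and the eigenvalue is $E+2\pi^2\mathsf P^2/(nL^2)$. Let $\Psi=e^{-W}$ be the normalized ground state of $H$, and $E_n(\ell)$ its energy. In the ground state of $\mathbf H$, the vector $u$ has the $S$-invariant law $\mu=\Psi^2du$, and $\psi$ is uniform and independent of $u$.

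We extend $U$ and $W$ from $\Gamma$ by translation invariance, and set
$$b=-\nabla W,\qquad A=\nabla^2W,\qquad M=\nabla^2U,\qquad \cL=\tfrac12\Delta+b\cdot\nabla.$$
Then $-\cL=\Psi^{-1}(H-E_n)\Psi$, and for $n$-periodic $w$,
\begin{equation}\label{M}
\ip{w}{Mw}=\sum_{j=0}^{n-1}\sum_{r\ge1}m_{j,r}|w_{j+r}-w_j|^2 .
\end{equation}
We use three facts from \cite{BL}.
\begin{enumerate}
\item[(B1)] If $M\ge\kappa^2$ on $\Gamma$, then $A\ge\kappa$ on $\Gamma$. Since $y_j\le L$, this holds with some $\kappa=\kappa(n,\ell)>0$. In particular, $\mu$ is log-concave.
\item[(B2)] $E_n(\ell)$ is convex in $\ell$. This follows from Pr\'ekopa's theorem and the Feynman--Kac formula, since $U$ is jointly convex in $(u,\ell)$.
\item[(B3)] For a density proportional to $e^{-G}$ on a convex set, with $\nabla^2G>0$, one has $\Var F\le\E\ip{\nabla F}{(\nabla^2G)^{-1}\nabla F}$.
\end{enumerate}

\begin{lemma}\label{mom}
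For every $1\le p<\infty$ we have $\|y_0\|_p+\|1/y_0\|_p\le C_p$, and
\begin{equation}\label{mb}
\|V'(z_{0,r})\|_p\le C_pr^{-2-\delta},\qquad\|m_{0,r}\|_p\le C_pr^{-3-\delta},\qquad\|1/m_{0,1}\|_p\le C_p .
\end{equation}
For fixed $n$, the derivatives of $W$ of orders $1,2,3$ belong to every $L^p(\mu)$.
\end{lemma}

By Lemma \ref{mom}, we may cut off near $\partial D$ and integrate by parts:
\begin{equation}\label{ibp}
\E\nabla\varphi=-2\E[\varphi\, b]\qquad\text{if }\varphi,\nabla\varphi\in L^2(\mu).
\end{equation}
For $k\in\frac{2\pi}{n}\Z\cap(-\pi,\pi]$, $k\ne0$, let $\ek=n^{-1/2}(e^{ikj})_j$, $\hat u_k=\ip{\ek}{u}$ and $\hat b_k=\ip{\ek}{b}$. Then $\cL\hat u_k=\hat b_k$, and (\ref{ibp}) gives
\begin{equation}\label{sum}
\E\,\overline{\hat u_k}\,\hat b_k=-\tfrac12,\qquad \E|\hat b_k|^2=\tfrac12\E\ip{\ek}{A\ek}.
\end{equation}

Next, we realize all these systems on one probability space. Let $(B_j)_{j\in\Z}$ be independent two-sided Brownian motions, and let $\cF_t$ be generated by their increments up to time $t$. For a random variable $\phi$, we write $\phi(t)$ for its composition with the shift of the increments by time $t$. The system of size $n$ uses the labels $-\lfloor n/2\rfloor\le j<\lceil n/2\rceil$, identified with $\Z/n\Z$. Let $\tau$ be the shift $(\tau B)_j=B_{j+1}$. Let $\tau_n$ shift the $n$ labels above cyclically and fix the others. Both maps preserve the measure and $\cF_0$. Approximating by functions of finitely many $B_j$, we see that
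\begin{equation}\label{shift}
\phi\circ\tau_n^j\to\phi\circ\tau^j\quad\text{in }L^p,\qquad\text{for }\phi\in L^p,\ p<\infty,\ j\in\Z .
\end{equation}

The diffusion with generator $\cL$ solves $du=b(u)\,dt+dB^\Gamma$, where $B^\Gamma$ is the projection of the $n$ noises onto $\Gamma$. It never leaves $D$ and is reversible for $\mu$. We denote its semigroup by $P_t$. By (B1), two solutions with the same noise approach each other at rate $\kappa$. Hence there is a unique stationary solution $u(t)$, which is an $\cF_t$-measurable function of the noise and satisfies $u_j=u_0\circ\tau_n^j$. From now on $u=u(0)$, and $b,A,M,y_j$ are evaluated along this solution.

Let $\cA$ be the space of bounded $\cF_0$-measurable $\phi$ such that $\phi(t)-\phi(0)=\int_0^t\dot\phi(t')dt'$ for some $\dot\phi\in L^2$.

\begin{lemma}\label{ito}
Let $w(t)\in\C^n$ be bounded, adapted and absolutely continuous, with $\E\int_0^T|\dot w|^2dt<\infty$. Then
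\begin{align}
\E\ip{b}{w}\Big|_0^T&=\E\int_0^T\big(\ip{b}{\dot w}+\ip{\nabla U}{w}\big)dt,\label{EL}\\
\E\ip{w}{Aw}\Big|_0^T&=\E\int_0^T\big(|\dot w+Aw|^2-|\dot w|^2-\ip{w}{Mw}\big)dt.\label{Ric}
\end{align}
If the coordinates of $w$ belong to $\cA$, the left-hand sides vanish.
\end{lemma}

\begin{lemma}\label{var}
For each $k$ there is $\sigma\in\cA$ with $\E\sigma=1$ and
\begin{equation}\label{bloch}
\E\Big[|\dot\sigma|^2+\sum_{r\ge1}m_{0,r}|e^{ikr}\sigma\circ\tau_n^r-\sigma|^2\Big]\le\big(2\E|\hat u_k|^2\big)^{-2}.
\end{equation}
Moreover, for $1\le r\le n/2$,
\begin{equation}\label{crude}
\E|\hat u_k|^2\le C/|k|,\qquad\E|\hat b_k|^2\le C|k|,\qquad\|u_r-u_0\|_4^2\le C\log(1+r).
\end{equation}
\end{lemma}

The next lemma constructs the infinite system as a function of the noise.

\begin{lemma}\label{lim}
For each $\ell>0$ there is an $\cF_0$-measurable $y^\ell>0$ with the following property. If $n\to\infty$ and $\ell_n\to\ell$, then the gap $y_0$ of the system $(n,\ell_n)$ converges to $y^\ell$ in $L^1$.
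\end{lemma}

\section{Main theorems}
We begin with the thermodynamics, which fixes the constants.

\begin{theorem}\label{energy}
The limit $\en(\ell)=\lim_{n\to\infty}E_n(\ell)/n$ exists. It is $C^2$ on $(0,\infty)$, and $\en''>0$.
\end{theorem}

Fix $\ell>0$ and define
\begin{equation}\label{const}
v=\sqrt{\en''(\ell)},\quad c_s=\ell v,\quad K=\frac{\pi}{\ell c_s},\quad\beta=\frac2K,\quad\omega_k=v|k|\Big(1-\frac{|k|}{2\pi}\Big).
\end{equation}
Let $u^g$ be the Gaussian vector on $\Gamma$ with density proportional to $\exp(-\sum_k\omega_k|\hat u_k|^2)$, so that $\E|\hat u^g_k|^2=1/(2\omega_k)$. By the identity $\sum_{r=1}^{n-1}\frac{\sin^2(\pi pr/n)}{\sin^2(\pi r/n)}=p(n-p)$, the vector $t=2\pi u^g/\ell$ has exactly the law (\ref{gauss}).

The following proposition says that a single long wave is an approximate eigenfunction.

\begin{proposition}\label{phonon}
There is a bounded function $\varepsilon(k)$, independent of $n$, with $\varepsilon(k)\to0$ as $k\to0$, such that
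$$\|(H-E_n-\omega_k)\hat u_k\Psi\|_{L^2(D)}^2=\E|\hat b_k+\omega_k\hat u_k|^2\le\varepsilon(k)\,\omega_k/2 .$$
\end{proposition}

For $k=2\pi p/n$ with $1\le p<n/2$, let $Y_{2p-1}$ and $Y_{2p}$ be the real and imaginary parts of $2\sqrt{\omega_k}\,\hat u_k$.

\begin{theorem}\label{approx}
There is an $S$-invariant coupling of $u$ and $u^g$ such that, for all $n$ and $k$,
$$\E|\hat u_k-\hat u_k^g|^2\le\varepsilon(k)\,\E|\hat u_k^g|^2 .$$
For each fixed $d$, the vector $(Y_1,\dots,Y_{2d})$ converges in total variation to a standard Gaussian vector.
\end{theorem}

The main theorem identifies the whole low-lying spectrum. Let $\mathbf E_0\le\mathbf E_1\le\cdots$ be the eigenvalues of $\mathbf H$. Let $\nu_0\le\nu_1\le\cdots$ list, with multiplicity, the numbers $KJ^2+\sum_{p\ne0}|p|N_p$, where $J\in\Z$ and $(N_p)$ is a finitely supported family of nonnegative integers.

\begin{theorem}\label{spec}
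For every $\ell>0$ and every $j\ge0$,
$$\lim_{n\to\infty}\frac{L}{2\pi c_s}(\mathbf E_j-\mathbf E_0)=\nu_j .$$
\end{theorem}

We end with two corollaries on the particles in the ground state.

\begin{corollary}\label{clt}
The conclusion of Theorem \ref{joh} holds for $\theta_j=2\pi x_j/L$, with $\beta$ given by (\ref{const}).
\end{corollary}

\begin{corollary}\label{logvar}
Let $r\to\infty$ with $r\le n/2$. Then $\Var(x_r-x_0)=(1+o(1))\frac{K\ell^2}{\pi^2}\log r$, and the normalized distance $x_r-x_0$ converges in law to $N(0,1)$.
\end{corollary}

\begin{remark}
The higher order terms are not negligible. Dropping them from $U$ would give $v^2=\sum_rr^2V''(r\ell)$, whereas the correct value is $\en''(\ell)$. In the solvable case (\ref{suth}), these two numbers have the ratio $1-2/\beta$.
\end{remark}

\begin{remark}
We obtain no rate for $\varepsilon(k)$. We do not treat non-convex potentials or cores as weak as $x^{-2}$. We also do not prove Haldane's exponents for the oscillating part of the correlations or for the one-body density matrix.
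\end{remark}

\section{Proofs of the Lemmas in Section 2}

\begin{proof}(Lemma \ref{mom})
The gap $y_0$ is positive and log-concave, with mean $\ell$ by symmetry. Hence $\|y_0\|_p\le C_p$.

Confining particle $j$ to the interval of length $\ell/2$ centered at $j\ell$ gives
\begin{equation}\label{trial}
0\le E_n(\ell)/n\le2\pi^2\ell^{-2}+\sum_{r\ge1}V\big((r-\tfrac12)\ell\big).
\end{equation}
With (B2), this implies $E_n(\ell)-E_n(\ell+1/n)\le C$. The map $y_0\mapsto y_0+1$ sends wave functions on the circle of length $L$ to wave functions on the circle of length $L+1$. It preserves the kinetic energy and decreases no distance, so the new potential is at most $U-V(y_0)+V(1)$. Therefore $H-V(y_0)+V(1)\ge E_n(\ell+1/n)$, and so
$$V(y_0)\le H-E_n(\ell)+C$$
as quadratic forms. Applied to $\varphi(y_0)\Psi$, this gives $\E[\varphi^2V(y_0)]\le\E[\varphi'^2]+C\E[\varphi^2]$. For $\varphi(y)=(y+\eta)^{-p}$ we get
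$$\E\big[(y_0+\eta)^{-2p}\big(V(y_0)-p^2y_0^{-2}-C\big)\big]\le0 .$$
Since $s>2$, the second factor exceeds $1$ for $y_0\le c_p$. On $y_0>c_p$, the product is bounded below uniformly in $\eta$. Letting $\eta\to0$ yields $\E y_0^{-2p}\le C_p$. By Jensen's inequality $\|1/z_{0,r}\|_p\le C_p/r$, and (\ref{mb}) follows from (\ref{V}).

Finally, fix $n$, and consider the ball around $u$ of radius $\rho=c_n(\min_jy_j)^{C}$. After rescaling to the unit ball, the potential $\rho^2(U-E_n)$ is bounded in $C^2$. The Harnack and Schauder estimates give $|\nabla^i\Psi|\le C_n\rho^{-i}\Psi$ for $i\le3$. The last claim now follows from the negative moments.
\end{proof}

\begin{proof}(Lemma \ref{ito})
The eigenvalue equation reads $\frac12\Delta W-\frac12|\nabla W|^2+U=E_n$. Differentiating it once and twice, we obtain
$$\cL b=\nabla U,\qquad\cL A=A^2-M .$$
Apply It\^o's formula to $\ip{b}{w}$ and $\ip{w}{Aw}$. The stochastic integrals have mean zero by Lemma \ref{mom}. The last claim follows from stationarity.
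\end{proof}

Suppose that $w(0)=\ek$ and $\|w(t)\|_\infty\to0$ as $t\to\infty$. Then (\ref{sum}) and (\ref{Ric}) give
\begin{equation}\label{bup}
2\E|\hat b_k|^2\le\E\int_0^\infty\big(|\dot w|^2+\ip{w}{Mw}\big)dt .
\end{equation}

\begin{proof}(Lemma \ref{var})
Let $g=\int_0^\infty P_t\hat u_k\,dt=(-\cL)^{-1}\hat u_k$, $h=\nabla\bar g$ and $\chi=\E|h|^2=2\E[\bar g\hat u_k]$. By (\ref{sum}) and the Cauchy--Schwarz inequality for the spectral measure of $\hat u_k$,
\begin{equation}\label{cs}
\big(\E|\hat u_k|^2\big)^2\le\E\big[\overline{\hat u_k}(-\cL\hat u_k)\big]\,\E[\bar g\hat u_k]=\chi/4 .
\end{equation}
The contraction of the diffusion shows that $h$ is bounded. Differentiating the equation for $\bar g$ gives $\cL h=Ah-\ek$.

Let $w$ be the bounded stationary solution of $\dot w=-Aw+h$, which exists by (B1). Its coordinates belong to $\cA$. By (\ref{Ric}),
$$\E\big[|\dot w|^2+\ip{w}{Mw}\big]=\chi .$$
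The bounded stationary process $\ip{h}{w}$ has the bounded drift $|h|^2-\ip{\ek}{w}$, so $\E\ip{\ek}{w}=\chi$. Since $g\circ S=e^{ik}g$, we have $w_j=e^{ikj}w_0\circ\tau_n^j$. Hence $\sigma=\sqrt n\,w_0/\chi$ has mean one, and the left-hand side of (\ref{bloch}) equals $1/\chi$. Now (\ref{cs}) proves (\ref{bloch}).

Keeping only the term $r=1$ in (\ref{bloch}), we find
$$|e^{ik}-1|^2=\big|\E(e^{ik}\sigma\circ\tau_n-\sigma)\big|^2\le\E[1/m_{0,1}]\,\big(2\E|\hat u_k|^2\big)^{-2}.$$
This is the first bound in (\ref{crude}). The second follows from (\ref{bup}) with $w=e^{-|k|t}\ek$, because $\sum_rr^2\E m_{0,r}\le C$. Different Fourier modes are orthogonal by symmetry, so
$$\E(u_r-u_0)^2\le\frac Cn\sum_k\frac{\min(k^2r^2,1)}{|k|}\le C\log(1+r).$$
The $L^4$ and $L^2$ norms of a log-concave variable are comparable, which gives the third bound.
\end{proof}

\begin{proof}(Lemma \ref{lim})
Fix $R\ge2$. Consider two systems $(n,\ell)$ and $(n',\ell')$ with $n,n'\ge10R$ and $|\ell-\ell'|\le1/R$. Primes refer to the second system. Let $\chi_j=\min\{1,(2-2|j|/R)_+\}$. For $|j|\le2R$ put
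$$d_j=u_j-u_j'+j(\ell-\ell'),\qquad w_j=d_j-\frac{\sum_i\chi_i^2d_i}{\sum_i\chi_i^2}.$$
The noise cancels in $d_j-d_i$. Hence $w_j\in\cA$, and $\dot w_j$ is $b_j-b_j'$ minus its weighted mean. By (\ref{crude}), $\|w_j\|_4^2\le C\log R$.

Apply (\ref{EL}) in both systems to the vector $(\chi_j^2w_j)_j$, extended by zero to the other labels, and subtract. The kinetic terms give $\E\sum_j\chi_j^2\dot w_j^2\ge0$. By (\ref{mb}), the potential terms with $r>R$ contribute at most $CR^{-\delta}\log R$ in absolute value. For $r\le R$, only pairs inside $[-2R,2R]$ occur, and
$$V'(z_{j,r})-V'(z'_{j,r})=\bar m_{j,r}(w_{j+r}-w_j),$$
where
\begin{equation}\label{sec}
\bar m_{j,r}=\int_0^1V''\big(az_{j,r}+(1-a)z'_{j,r}\big)\,da .
\end{equation}
By (\ref{V}), $\bar m_{j,r}$ obeys the same bounds (\ref{mb}) as $m_{j,r}$. We use the identity
$$(w_i-w_j)(\chi_i^2w_i-\chi_j^2w_j)=(\chi_iw_i-\chi_jw_j)^2-w_iw_j(\chi_i-\chi_j)^2$$
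and keep only the square belonging to the pair $(0,1)$. This gives
\begin{align*}
\E\big[\bar m_{0,1}(y_0-y_0')^2\big]&\le CR^{-\delta}\log R+C\log R\sum_{|j|\le2R}\sum_{r\ge1}\frac{r^2}{R^2}\|\bar m_{j,r}\|_2\\
&\le CR^{-\delta}\log R .
\end{align*}
Since $\E[1/\bar m_{0,1}]\le C$, we get $(\E|y_0-y_0'|)^2\le CR^{-\delta}\log R$. Thus the gaps form a Cauchy sequence in $L^1$. The limit is positive by Lemma \ref{mom}.
\end{proof}

\section{Estimate of the effective stiffness}
For a random variable $\xi$, write $\xi^{(r)}=\sum_{j=0}^{r-1}\xi\circ\tau^j$. Fix $\ell$ and put $m_r=V''((y^\ell)^{(r)})$. Call a pair $(\alpha,\xi)$ of real $\cF_0$-measurable variables \emph{admissible} if $\alpha\in L^2$, $\xi\in L^1$, $\E\xi=1$ and
$$\xi(t)-\xi(0)=\int_0^t(\alpha\circ\tau-\alpha)(t')\,dt'.$$
Define
$$Q(\alpha,\xi)=\E\Big[\alpha^2+\sum_{r\ge1}m_r(\xi^{(r)})^2\Big],\qquad v_*(\ell)^2=\inf_{\text{admissible}}Q(\alpha,\xi).$$
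The bounds (\ref{mb}) pass to $m_r$. Hence
$$0<1/\E[1/m_1]\le v_*^2\le\sum_rr^2\E m_r<\infty .$$
Every real $\phi\in\cA$ gives an admissible pair $(\dot\phi,1+\phi\circ\tau-\phi)$, whose energy we denote by $Q(\phi)$. These pairs suffice. The truncation in the proof is a familiar device in degenerate homogenization.

\begin{lemma}\label{dense}
We have $v_*^2=\inf\{Q(\phi):\phi\in\cA\text{ real}\}$.
\end{lemma}

\begin{proof}
Let $(\alpha,\xi)$ be admissible with finite energy. Put $\Phi_i=\xi^{(i)}-i$ and
$$\phi_R=-\sum_{i=1}^R\tanh(\Phi_i/R).$$
Since $\dot\Phi_i=\alpha\circ\tau^i-\alpha$, we have $\phi_R\in\cA$ and
$$\dot\phi_R=\frac1R\sum_{i=1}^R\tanh'(\Phi_i/R)\,(\alpha-\alpha\circ\tau^i).$$
By the ergodic theorem, $\max_{i\le2R}|\Phi_i|/R\to0$ almost surely, and the averages of $\alpha\circ\tau^i$ and $|\alpha|\circ\tau^i$ converge in $L^2$. Hence $\dot\phi_R\to\alpha-\E\alpha$ in $L^2$.

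Since $\Phi_i\circ\tau^r=\Phi_{i+r}-\Phi_r$,
$$\phi_R\circ\tau^r-\phi_R=\sum_{i=1}^R\Big[\tanh\frac{\Phi_i}R-\tanh\frac{\Phi_i-\Phi_r}R\Big]+\Big(\sum_{i=1}^R-\sum_{i=r+1}^{R+r}\Big)\tanh\frac{\Phi_i-\Phi_r}{R}.$$
The last expression has at most $2r$ terms after cancellation. So the right-hand side is bounded by $|\Phi_r|+2r$, and it tends to $\Phi_r$ almost surely. Dominated convergence gives $\lim_RQ(\phi_R)\le Q(\alpha,\xi)$.
\end{proof}

Now let $n\to\infty$, $\ell_n,\ell_n'\to\ell$ and $k_n\to0$, where $k_n=0$ is allowed. Let $m_r^n$ be the weight $\bar m_{0,r}$ from (\ref{sec}) for the systems $(n,\ell_n)$ and $(n,\ell_n')$. If $\ell_n=\ell_n'$, this is just $m_{0,r}$. By Lemmas \ref{mom} and \ref{lim} and by (\ref{shift}),
\begin{equation}\label{mconv}
m_r^n\to m_r\ \text{ in }L^1,\qquad \E m_r^n\le Cr^{-3-\delta},\qquad\|1/m_1^n\|_2\le C .
\end{equation}

\begin{lemma}\label{lsc}
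Let $\alpha_n,\xi_n\in L^2$ be complex and $\cF_0$-measurable, with $\E\xi_n\to1$ and
$$\xi_n(t)-\xi_n(0)=\int_0^t(e^{ik_n}\alpha_n\circ\tau_n-\alpha_n)(t')\,dt'.$$
Put $\xi_{n,r}=\sum_{j=0}^{r-1}e^{ik_nj}\xi_n\circ\tau_n^j$. Then
$$\liminf_{n\to\infty}\E\Big[|\alpha_n|^2+\sum_{r\ge1}m_r^n|\xi_{n,r}|^2\Big]\ge v_*(\ell)^2 .$$
\end{lemma}

\begin{proof}
Pass to a subsequence realizing the lower limit, which we may assume finite. Then $\alpha_n$ is bounded in $L^2$. By H\"older's inequality and (\ref{mconv}), $\xi_n$ is bounded in $L^{4/3}$. Let $\alpha$ and $\xi$ be weak limits along a further subsequence. Applying (\ref{shift}) to test functions, we see that $\alpha_n\circ\tau_n\rightharpoonup\alpha\circ\tau$ and $\xi_{n,r}\rightharpoonup\xi^{(r)}$. Hence the real parts of $\alpha$ and $\xi$ form an admissible pair.

For fixed $r$ and $G$, the variable $\min(m^n_r,G)^{1/2}$ converges in $L^4$. Its product with $\xi_{n,r}$ is bounded in $L^2$, so it converges weakly in $L^2$ to $\min(m_r,G)^{1/2}\xi^{(r)}$. Use weak lower semicontinuity for the terms with $r\le G$, and then let $G\to\infty$.
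\end{proof}

\section{Proof of Theorem \ref{energy}, Proposition \ref{phonon} and Theorem \ref{approx}}
We divide the proof into three steps. The first identifies $v_*$ with $v$. The second bounds the position and the momentum of a long wave. The third combines the two bounds.

\subsection{Step 1: The stiffness is the second derivative of the energy}
Put $\pr_n(\ell)=\sum_rr\,\E V'(z_{0,r})$. By Lemmas \ref{mom} and \ref{lim}, $\pr_n$ converges pointwise to a function $\pr$, and it is locally bounded uniformly in $n$.

Take $\ell'\ne\ell$ and the same $n$, and let $w=u'-u$. The coordinates of $w$ belong to $\cA$, and
$$\dot w=b'-b,\qquad z'_{j,r}-z_{j,r}=r(\ell'-\ell)+w_{j+r}-w_j .$$
Since $E_n=\E[\frac12|b|^2+U]$, convexity and (\ref{EL}) give
$$E_n(\ell')-E_n(\ell)\ge\E\big[\ip{b}{\dot w}+\ip{\nabla U}{w}\big]+n(\ell'-\ell)\pr_n(\ell)=n(\ell'-\ell)\pr_n(\ell).$$
Thus $\pr_n$ is a subgradient of $E_n/n$ at every point. By (\ref{trial}), $E_n(\ell)/n\to0$ as $\ell\to\infty$, uniformly in $n$. It follows that $\en$ exists and that $\en(\ell')-\en(\ell)=\int_\ell^{\ell'}\pr$.

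For real $\phi\in\cA$, let
$$Q_n(\phi)=\E\Big[\dot\phi^2+\sum_r\bar m_{0,r}(r+\phi\circ\tau_n^r-\phi)^2\Big],$$
and put $\phi_*=w_0/(\ell'-\ell)$. Apply (\ref{EL}) in both systems to the vector $(\phi\circ\tau_n^j)_j$, and subtract. We obtain
$$\E\Big[\dot\phi_*\dot\phi+\sum_r\bar m_{0,r}(r+\phi_*\circ\tau_n^r-\phi_*)(\phi\circ\tau_n^r-\phi)\Big]=0 .$$
Hence $\phi_*$ minimizes $Q_n$. Taking $\phi=\phi_*$ shows that
$$Q_n(\phi_*)=\sum_rr\,\E\big[\bar m_{0,r}(r+\phi_*\circ\tau_n^r-\phi_*)\big]=\frac{\pr_n(\ell')-\pr_n(\ell)}{\ell'-\ell}.$$

Let $n\to\infty$ and $\ell,\ell'\to\ell_0$ in any manner. By Lemma \ref{lsc} with $k_n=0$, we have $\liminf Q_n(\phi_*)\ge v_*(\ell_0)^2$. For fixed $\phi$, (\ref{shift}) and (\ref{mconv}) give $Q_n(\phi)\to Q(\phi)$. So Lemma \ref{dense} yields $\limsup Q_n(\phi_*)\le v_*(\ell_0)^2$. Therefore
$$\lim_{\ell,\ell'\to\ell_0}\frac{\pr(\ell')-\pr(\ell)}{\ell'-\ell}=v_*(\ell_0)^2\qquad\text{for every }\ell_0 .$$
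Since both endpoints vary, $\pr$ is $C^1$, with $\pr'=v_*^2>0$. This proves Theorem \ref{energy} and shows that $v_*=v$.

\subsection{Step 2: Position and momentum of a long wave}
Fix $\ell$, and let $k=k_n\to0$ with $k\ne0$. This forces $n\to\infty$. Take $\sigma$ from Lemma \ref{var}, and apply Lemma \ref{lsc} to
$$\alpha_n=\frac{\dot\sigma}{ik},\qquad\xi_n=\frac{e^{ik}\sigma\circ\tau_n-\sigma}{ik}.$$
The left-hand side of (\ref{bloch}) is then at least $(1-o(1))v^2k^2$. Hence
\begin{equation}\label{pos}
\E|\hat u_k|^2\le\frac{1+o(1)}{2v|k|}.
\end{equation}

Next, fix a real $\phi\in\cA$, and use (\ref{bup}) with
$$w_j(t)=n^{-1/2}e^{ikj}e^{-v|k|t}\big(1+ik\min(t,1)\,(\phi\circ\tau_n^j)(t)\big).$$
The times $t\le1$ contribute $O(k^2)$. For $t\ge1$, the expected integrand is $k^2e^{-2v|k|t}$ times
$$\E\Big[\big|v(1+ik\phi)-i\,\mathrm{sgn}(k)\dot\phi\big|^2+\sum_rm_{0,r}\Big|\frac{e^{ikr}-1}{ik}+e^{ikr}\phi\circ\tau_n^r-\phi\Big|^2\Big].$$
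By (\ref{shift}) and (\ref{mconv}), this tends to $v^2+Q(\phi)$. We integrate in $t$ and optimize over $\phi$, using Lemma \ref{dense}. The result is
\begin{equation}\label{momentum}
\E|\hat b_k|^2\le(1+o(1))\frac{v|k|}{2}.
\end{equation}

\subsection{Step 3: Combining Step 1 and Step 2}
By (\ref{sum}), (\ref{pos}) and (\ref{momentum}),
$$\E|\hat b_k+\omega_k\hat u_k|^2=\E|\hat b_k|^2+\omega_k^2\E|\hat u_k|^2-\omega_k=o(|k|)$$
along every sequence with $k\to0$. By (\ref{crude}), the same quantity is $O(|k|)$ for all $n$ and $k$. This proves Proposition \ref{phonon}.

Define $\hat u_k^g=\int_{-\infty}^0e^{\omega_kt}\,d\ip{\ek}{B(t)}$. This is an $S$-invariant coupling with the required Gaussian law. Since $d\hat u_k=\hat b_k\,dt+d\ip{\ek}{B}$,
$$\hat u_k-\hat u_k^g=\int_{-\infty}^0e^{\omega_kt}(\hat b_k+\omega_k\hat u_k)(t)\,dt .$$
Minkowski's inequality and Proposition \ref{phonon} give the first claim of Theorem \ref{approx}.

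For the second claim, let $Y=(Y_1,\dots,Y_{2d})$. Write $Y_a=\sqrt{2\omega^a}\ip{\mathsf f_a}{u}$, where the $\mathsf f_a$ are the real orthonormal Fourier vectors and $\omega^a$ is the corresponding frequency. Thus $n\omega^a\to2\pi vp_a$ with $p_a=\lceil a/2\rceil$. By Proposition \ref{phonon},
\begin{equation}\label{zeta}
\zeta_a:=Y_a+\sqrt{2/\omega^a}\,\ip{\mathsf f_a}{b}\to0\quad\text{in }L^2 .
\end{equation}
By (\ref{ibp}), $\E\,\partial_af(Y)=\E[f(Y)(Y_a-\zeta_a)]$ for every test function $f$. So the Fisher information of $Y$ relative to the standard Gaussian law is
$$\sum_a\E\big[\E(\zeta_a|Y)^2\big]\to0 .$$
The Gaussian logarithmic Sobolev inequality and Pinsker's inequality complete the proof of Theorem \ref{approx}. \qed

\section{Proof of Theorem \ref{spec}}
Theorem \ref{approx} and (\ref{zeta}) will provide enough approximate eigenfunctions. The main task is to show that there are no other states of energy $O(1/n)$. Fix $C_0$. We call $g$ a \emph{low eigenfunction} if
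$$-\cL g=\lambda g,\qquad\E|g|^2=1,\qquad\lambda\le C_0/n .$$
Constants in this section may depend on $C_0$.

We need Wang's Harnack inequality \cite{Wa}, and we recall its proof by coupling \cite{ATW}. Run two diffusions with the same noise from $x,x'\in D$. Until they meet, push the first toward the second with an extra drift of size $|x-x'|/t$. By (B1), they meet by time $t$. The Girsanov density has second moment at most $e^{|x-x'|^2/t}$. Hence
\begin{equation}\label{har}
|P_tf(x)|^2\le e^{|x-x'|^2/t}P_t|f|^2(x'),\qquad\|\nabla P_tf\|_\infty\le t^{-1/2}\|f\|_\infty .
\end{equation}
Since $D$ is bounded, it follows that every eigenfunction is bounded and Lipschitz.

\begin{lemma}\label{ui}
The variables $|g|^2$, taken over all $n$ and all low eigenfunctions $g$, are uniformly integrable.
\end{lemma}

\begin{proof}
Let $\varphi=((1+|g|^2)/2)^{1/2}$ and $\tilde\mu=\varphi^2\mu$. We first couple $\tilde\mu$ with $\mu$. Let $\tilde u$ be the diffusion with drift $\tilde b=b+\nabla\log\varphi$, driven by the same noise as $u$. We start it at time $0$ from an independent sample of its invariant law $\tilde\mu$. Then
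$$\E\big[\tfrac12|\tilde b(\tilde u)|^2+U(\tilde u)\big]=\ip{\varphi\Psi}{H\varphi\Psi}\le E_n+\lambda .$$
Let $w=\tilde u-u$ and $\mathcal R=U(\tilde u)-U(u)-\ip{\nabla U(u)}{w}$. Since $\dot w=\tilde b(\tilde u)-b(u)$, the last bound says that at every time
$$\E\big[\tfrac12|\dot w|^2+\mathcal R+\ip{b}{\dot w}+\ip{\nabla U}{w}\big]\le\lambda .$$
By (\ref{EL}), the last two terms have a vanishing time average as $T\to\infty$. Hence there is a time at which $\E\mathcal R\le C/n$. We work at that time.

Let $d_j=\tilde y_j-y_j$ and $\Sigma=\sum_j(1+y_j)^q$, so that $\E\Sigma\le Cn$. By convexity and (\ref{V}),
$$\mathcal R\ge c\sum_j(1+y_j)^{-q}\min(d_j^2,|d_j|).$$
Consequently,
$$n^{-1/2}|\tilde u-u|\le\sum_j|d_j|\le C\big(\sqrt{\Sigma\mathcal R}+\Sigma\mathcal R\big),$$
and the right-hand side is tight.

Now let $\Omega\subset D$ be measurable. Since $|g|^2=e^{2\lambda n}|P_ng|^2\le e^{2C_0}P_n|g|^2$, reversibility and (\ref{har}) give
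$$\E[|g|^2\mathbf 1_\Omega]\le C\,\E\big[P_n\mathbf 1_\Omega(\tilde u)\big]\le C\,\E\min\Big\{1,\ e^{|\tilde u-u|^2/(2n)}\big(P_n\mathbf 1_\Omega(u)\big)^{1/2}\Big\}.$$
As $\E P_n\mathbf 1_\Omega(u)=\mu(\Omega)$, this tends to zero with $\mu(\Omega)$, uniformly in $n$ and $g$.
\end{proof}

\begin{lemma}\label{high}
Let $Y=(Y_1,\dots,Y_{2d})$ with $2d<n-1$. Every Lipschitz function $F$ on $D$ satisfies
$$\E\big|F-\E(F|Y)\big|^2\le Cn\,d^{-1/2}\|\nabla F\|_\infty^2 .$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the modes with $|k|>2\pi d/n$. Let $\rho(u)\ge\kappa$ be the minimum of $\ip{w}{A(u)w}$ over unit vectors $w$ in the range of $\Pi$. By (B3), applied conditionally on $Y$, it suffices to show that $\E[1/\rho]\le Cn/\sqrt d$.

Choose $w(0)$ measurably in a minimizing direction, with $|w(0)|=1/\rho$, and solve $\dot w=-Aw$. By (\ref{Ric}), for every $T>0$,
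$$I:=\E\int_0^T\big(|\dot w|^2+\ip{w}{Mw}\big)dt\le\E[1/\rho].$$
We have $|\hat w_k|\le Cn^{-1/2}|k|^{-1}\sum_j|w_{j+1}-w_j|$. Summing over the high modes and using (\ref{M}), we get
$$|\Pi w|^2\le\frac{Cn}{d}\Big(\sum_j|w_{j+1}-w_j|\Big)^2\le\frac{Cn}{d}\Big(\sum_j\frac1{m_{j,1}}\Big)\ip{w}{Mw}.$$
Take expectations in $|w(0)|\le|\Pi w(t)|+\int_0^T|\dot w|$, and average over $t\in[0,T]$. By the Cauchy--Schwarz inequality and (\ref{mb}),
$$\E[1/\rho]\le C\Big(\frac{n^2}{dT}+T\Big)^{1/2}I^{1/2}.$$
The choice $T=n/\sqrt d$ gives the claim.
\end{proof}

Let $\gamma$ be the standard Gaussian measure on $\R^{\mathbb N}$, and let
$$\cN=\sum_{a\ge1}p_a(-\partial_a^2+Y_a\partial_a)\quad\text{on }L^2(\gamma).$$
The eigenfunctions of $\cN$ are the Hermite polynomials. Its eigenvalues, with multiplicity, are the numbers $\sum_{p\ne0}|p|N_p$. The space $\cC=\bigcup_dC_c^\infty(\R^{2d})$ is a core for $\cN$. For $f\in\cC$,
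$$\cL[f(Y)]=\sum_a\omega^a\big(\partial_a^2f+(\zeta_a-Y_a)\partial_af\big)(Y).$$
So (\ref{zeta}) gives
\begin{equation}\label{quasi}
\big\|n\cL[f(Y)]+2\pi v(\cN f)(Y)\big\|_2\to0 .
\end{equation}
We say that functions $g_n$ on the systems of size $n$ \emph{converge} to $G\in L^2(\gamma)$ if, for every $\eta>0$, there is $f\in\cC$ with
$$\|G-f\|_2<\eta,\qquad\limsup_n\|g_n-f(Y)\|_2<\eta .$$
By Theorem \ref{approx}, inner products then converge.

\begin{lemma}\label{comp}
Every sequence of low eigenfunctions $g_n$, with $n\to\infty$, has a convergent subsequence.
\end{lemma}

\begin{proof}
Fix $\eta>0$. By Lemma \ref{ui}, there is a constant $\Lambda$ such that
$$F_n=e^{\lambda_nn}P_n\big(g_n\mathbf 1_{|g_n|\le\Lambda}\big)$$
satisfies $\|g_n-F_n\|_2\le\eta$ for all $n$. By (\ref{har}), $|F_n|\le C\Lambda$ and $|\nabla F_n|\le C\Lambda/\sqrt n$. By Lemma \ref{high}, we can fix $d$ so that $f_n(Y)=\E(F_n|Y)$ is within $\eta$ of $F_n$ in $L^2$.

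Let $\varrho_n$ be the density of $Y$. For a test function $\varphi$, (\ref{ibp}) gives
$$\int f_n\varrho_n\,\partial_a\varphi=-\E\Big[\varphi(Y)\Big(\frac{\ip{\mathsf f_a}{\nabla F_n}}{\sqrt{2\omega^a}}+F_n(\zeta_a-Y_a)\Big)\Big].$$
Hence $f_n\varrho_n$ is bounded in $W^{1,1}(\R^{2d})$. Also $|f_n|\le C\Lambda$, and $\varrho_n$ converges in $L^1$ to the Gaussian density. By Rellich's theorem, along a subsequence $\|f_n(Y)-f(Y)\|_2\to0$ for some bounded $f$. Approximating $f$ in $L^2(\gamma)$, we find $f_\eta\in\cC$ with
$$\limsup_n\|g_n-f_\eta(Y)\|_2\le3\eta .$$
Take $\eta=1/i$ and a diagonal subsequence. The functions $f_{1/i}$ are Cauchy in $L^2(\gamma)$, and $g_n$ converges to their limit.
\end{proof}

\begin{proof}(Theorem \ref{spec})
Let $\lambda_0^n\le\lambda_1^n\le\cdots$ be the eigenvalues of $-\cL$, and $\mathsf n_0\le\mathsf n_1\le\cdots$ those of $\cN$. By (\ref{quasi}), Theorem \ref{approx} and the min-max principle,
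$$\limsup_nn\lambda_j^n\le2\pi v\,\mathsf n_j .$$
Conversely, take orthonormal eigenfunctions for $\lambda^n_0,\dots,\lambda_j^n$. By Lemma \ref{comp}, any subsequence has a further subsequence along which they converge to orthonormal functions $G_0,\dots,G_j$, and $n\lambda_i^n\to\lambda_i$. By (\ref{quasi}), $G_i$ is orthogonal to $(2\pi v\cN-\lambda_i)\cC$. So it is an eigenfunction of $2\pi v\cN$ with eigenvalue $\lambda_i$, and therefore $\lambda_j\ge2\pi v\,\mathsf n_j$. Since $v/n=c_s/L$, we conclude that
\begin{equation}\label{internal}
\frac{L}{2\pi c_s}\lambda_j^n\to\mathsf n_j .
\end{equation}

It remains to restore the center of mass. Choose the eigenfunctions so that $g\circ S=e^{-2\pi i\mathsf P_0/n}g$ with $|\mathsf P_0|\le n/2$. We claim that $\mathsf P_0$ is bounded over all low eigenfunctions. Suppose not, and take a convergent sequence $g_n\to G$ with $|\mathsf P_0|\to\infty$. The shift $S$ multiplies $Y_{2p-1}+iY_{2p}$ by $e^{2\pi ip/n}$. Monomials in these variables and their conjugates, multiplied by radial cutoffs, span a dense subspace of $L^2(\gamma)$. Under $S$, each such function is multiplied by $e^{2\pi i\mathsf m/n}$ with a fixed integer $\mathsf m$, so it is orthogonal to $g_n$ for large $n$. Then $G=0$, which contradicts $\|G\|_2=1$.

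By (\ref{sep}), each low eigenfunction gives one eigenfunction of $\mathbf H$ for every $\mathsf P=\mathsf P_0+Jn$, $J\in\Z$. Its additional energy is
$$\frac{2\pi^2\mathsf P^2}{nL^2}=\frac{2\pi c_s}{L}\Big(KJ^2+O\Big(\frac{|J|+1}{n}\Big)\Big).$$
Both parts of the excitation energy are nonnegative. So only low eigenfunctions and bounded $J$ produce excitation energies of order $1/L$. Together with (\ref{internal}), this proves the theorem.
\end{proof}

\section{Proofs of Corollaries \ref{clt} and \ref{logvar}}

\begin{proof}(Corollary \ref{clt})
We may assume $\gamma<1$. Write $\theta_j=a_j+t_j/n$, where $a_j=2\pi j/n+2\pi\psi/L$ and $t_j=2\pi u_j/\ell$. By (\ref{crude}), $\E t_j^2\le C\log n$. By Jackson's theorem, $\sum_jf(a_j)=nc_0+O(n^{-\gamma})$. Taylor's formula then gives
$$\sum_jf(\theta_j)-nc_0=\frac1n\sum_jf'(a_j)t_j+o(1)\quad\text{in }L^1 .$$
Since $\E|\hat u_k|^2\le Cn$, the sum on the right has $L^2$ norm at most $C\|f'\|_\infty$. Thus it suffices to treat trigonometric polynomials $f$. For these, the sum is a linear combination of finitely many $Y_a$, with coefficients depending on the independent variable $\psi$. By Theorem \ref{approx}, it is asymptotically Gaussian with variance
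$$\sum_{p\ne0}p^2|c_p|^2\cdot\frac{\pi}{\ell^2v|p|}=\frac2\beta\sum_{p\in\Z}|p||c_p|^2. \qedhere$$
\end{proof}

\begin{proof}(Corollary \ref{logvar})
For the Gaussian vector,
$$\Var(u_r^g-u_0^g)=\frac1{\pi v}\sum_{p=1}^{n-1}\frac{1-\cos(2\pi pr/n)}{p}=\frac{\log r}{\pi v}+O(1),$$
and $\frac1{\pi v}=\frac{K\ell^2}{\pi^2}$. The coupling in Theorem \ref{approx} is $S$-invariant, so the Fourier modes of $u-u^g$ are orthogonal. Hence
$$\E\big|(u_r-u_0)-(u_r^g-u_0^g)\big|^2\le\frac1n\sum_k\varepsilon(k)\frac{1-\cos kr}{\omega_k}.$$
This is $o(\log r)$, because $\varepsilon(k)\to0$ and the modes with $|k|\ge\eta$ contribute $O_\eta(1)$. Both claims follow.
\end{proof}

\end{document}
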